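\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pre}{\trianglelefteq}
\DeclareMathOperator{\out}{out}

\begin{document}

\title[Quadratic triangulations for planar graphs]
{Quadratic triangulations of the spanning tree polytopes of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The spanning tree polytope of a graph is the convex hull of the indicator
vectors of its spanning trees. We prove that for every planar graph this
polytope has a regular unimodular flag triangulation. Equivalently, the toric
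ideal of a planar graphic matroid has a quadratic Gr\"obner basis. This settles
the Gr\"obner version of White's conjecture for planar graphs. The
triangulation is explicit: two trees are adjacent when the extra edges of one
of them, directed toward a root, run counterclockwise around their fundamental
cycles in the other. The result extends to the hypertree polytopes of all plane
bipartite graphs.
\end{abstract}

\maketitle

\section{Introduction}

Toric ideals of matroids have been studied extensively since
White~\cite{White} conjectured that they are generated by quadrics.
Blasiak~\cite{Blasiak} proved this for graphic matroids. Herzog and
Hibi~\cite{Herzog_Hibi} asked whether the toric ideal of a matroid, or of an
integer polymatroid, always has a quadratic Gr\"obner basis. For matroids this
is known as the Gr\"obner version of White's conjecture. It amounts to asking
for a \emph{quadratic triangulation} of the base polytope, that is, one which
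is regular, unimodular and flag. Backman and Liu~\cite{Backman_Liu} showed that
the first two properties can always be achieved. Recently De Loera, Ferroni,
Morales and Rambau~\cite{DFMR}, and independently Backman, Cheung, Laso\'n, Liu
and Micha{\l}ek~\cite{BCLLM}, proved that the Fano matroid has no quadratic
triangulation. The second group conjectures that every dyadic matroid, and so
every graphic matroid, does have one~\cite[Conjecture~6.5]{BCLLM}.

Few graphs are known to satisfy this conjecture. Quadratic triangulations exist
for base-sortable matroids~\cite{Blum} and polypositroids~\cite{Lam_Postnikov},
but a graphic matroid is base-sortable only when the graph has no $K_4$ minor.
Computer searches have treated matroids with at most eight
elements~\cite{BCLLM,HHKS}, and the property is preserved by
$2$-sums~\cite{Shibata}. None of these results applies to a $3$-connected
simple graph with more than eight edges.

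In this paper we prove the conjecture for all planar graphs. We give a rule
which decides when two spanning trees form an edge, and we show that the
cliques of this rule triangulate the polytope. The same proof answers the
question of Herzog and Hibi for a larger class of polymatroids, the hypertree
polytopes of plane bipartite graphs. The conjecture for arbitrary graphs
remains open.

Our main tool is a family of spanning trees of a plane bipartite graph which
was studied by K\'alm\'an~\cite{Kalman}, and which triangulates the root
polytope of the graph~\cite{Kalman,Kalman_Murakami}. We view these trees as the
optimal bases of a transportation problem. To decompose a lattice point of a
dilated hypertree polytope, we repeatedly subtract the hypertree of a basis
that is strongly feasible in the sense of Cunningham~\cite{Cunningham}.
Planarity guarantees that the remainder lies in the next smaller dilate. The
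resulting triangulation is a pulling refinement of a regular subdivision.
Backman and Santos~\cite{Backman_Santos} recently used pulling refinements of
cubical tilings to obtain quadratic triangulations of a different family, the
unimodular zonotopes.

Section~\ref{section_preliminaries} collects the background, and
Section~\ref{section_rule} states the main theorem. In
Section~\ref{section_tools} we introduce flows and potentials, and show that a
lattice point has at most one decomposition obeying our rule. Such a
decomposition is constructed in Section~\ref{section_existence}. The term order
which completes the proof is given in Section~\ref{section_order}. The final
section explains where the method stops.

\section{Preliminaries}
\label{section_preliminaries}

\subsection{Toric ideals and quadratic triangulations}

Let $P \subset \R^{E}$ be a lattice polytope and let $\Bbbk$ be a field.
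Introduce a variable $y_f$ for each $f \in P \cap \Z^{E}$. Two monomials
$y_{f_1} \cdots y_{f_m}$ and $y_{g_1} \cdots y_{g_m}$ of the same degree lie in
the same \emph{fiber} if $f_1 + \cdots + f_m = g_1 + \cdots + g_m$. The
\emph{toric ideal} $I_P$ is spanned over $\Bbbk$ by the differences of such
pairs. Hence, for any term order, a monomial lies outside the initial ideal of
$I_P$ exactly when it is the smallest monomial of its fiber.

The polytope $P$ has the \emph{integer decomposition property} if for each
$m \geq 1$ every lattice point of $mP$ is a sum of $m$ lattice points of $P$.
In this case $P \cap \Z^{E}$ affinely generates all lattice points of the
affine hull of $P$. A simplicial complex is \emph{flag} if every set of
pairwise adjacent vertices is a face. We use the following form
of~\cite[Proposition~1.11, Theorem~8.3, Corollaries~8.4 and~8.9]{Sturmfels}.

\begin{theorem}[Sturmfels]
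\label{theorem_Sturmfels}
Let $P$ have the integer decomposition property, and suppose that an initial
ideal $J$ of $I_P$ is generated by squarefree quadratic monomials. Then the
sets $F \subseteq P \cap \Z^{E}$ with $\prod_{f \in F} y_f \notin J$ are the
faces of a regular unimodular flag triangulation of $P$.
\end{theorem}

\subsection{The hypertree polytope}

Let $G$ be a connected simple bipartite graph with nonempty color classes $V$
and $E$. We call the elements of $V$ \emph{vertices}, the elements of $E$
\emph{hyperedges}, and the elements of $V \cup E$ \emph{nodes}. The edges of
$G$ are called \emph{links}, and $L$ is the set of links. We write a link as
$ve$, with $v \in V$ and $e \in E$, and we direct it from $v$ to $e$. Spanning
trees of $G$ are viewed as subsets of $L$.

\begin{definition}
The \emph{hypertree} of a spanning tree $\tau$ of $G$ is the vector
$f_\tau \in \Z^{E}$ given by $f_\tau(e) = \deg_\tau(e) - 1$. The
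\emph{hypertree polytope} $P_G$ is the convex hull of all hypertrees.
\end{definition}

These polytopes were studied by Postnikov~\cite{Postnikov}, as trimmed
generalized permutohedra, and by K\'alm\'an~\cite{Kalman}. They are base
polytopes of integer polymatroids. The main example arises from a connected
loopless graph $H = (V,E)$, possibly with parallel edges, by placing a new node
in the middle of each edge. A spanning tree of the resulting graph $G$ consists
of both links of each edge of a spanning tree $T$ of $H$, together with one
link of each remaining edge. Its hypertree is the indicator vector of $T$. Thus
$P_G$ is the spanning tree polytope of $H$.

For $A \subseteq E$ let $N(A) \subseteq V$ be the set of neighbors of $A$, and
write $x(A) = \sum_{e \in A} x(e)$. For $m \geq 0$ let $X_m$ be the set of
nonnegative vectors $x \in \Z^{E}$ satisfying
\begin{equation}
\label{equation_X}
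x(E) = m(|V|-1)
\quad \text{and} \quad
x(A) \leq m(|N(A)|-1)
\text{ for all } \emptyset \neq A \subseteq E .
\end{equation}
A spanning tree has at most $|A| + |N(A)| - 1$ links incident to a nonempty set
$A$. Hence every hypertree lies in $X_1$, and
\begin{equation}
\label{equation_inclusion}
mP_G \cap \Z^{E} \subseteq X_m .
\end{equation}
Equality is known to hold, and it will also follow from our proof.

\subsection{Clockwise trees}

From now on $G$ is embedded in the plane, and we fix a \emph{root} $r \in V$
which lies on the unbounded face.

For a closed walk $W$ let $\chi(W) \in \Z^{L}$ record how often each link is
traversed forward, minus how often it is traversed backward. For a bounded face
$F$ let $\partial F$ be the vector of its boundary walk, taken with $F$ on the
right. We recall two standard facts. The vectors $\partial F$ are linearly
independent, and every cycle $C$, traversed in either direction, satisfies
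\begin{equation}
\label{equation_faces}
\chi(C) = \pm \sum_{F \text{ inside } C} \partial F ,
\end{equation}
with the positive sign exactly when $C$ runs clockwise. By linear independence
we may fix a \emph{cost vector} $c \in \R^{L}$ such that
$c \cdot \partial F = 1$ for all bounded faces $F$. Then $c \cdot \chi(C)$ is
positive for clockwise cycles and negative for counterclockwise cycles.

For a spanning tree $\tau$ and a link $\ell \notin \tau$, let $C(\tau,\ell)$ be
the unique cycle in $\tau \cup \{\ell\}$, traversed in the direction of $\ell$.

\begin{definition}
A spanning tree $\tau$ of $G$ is a \emph{clockwise tree} if $C(\tau,\ell)$ runs
clockwise for every link $\ell \notin \tau$.
\end{definition}

These are the trees dual to the spanning arborescences of the directed dual
graph, rooted at the unbounded face. K\'alm\'an~\cite[Section~10]{Kalman} showed
that they represent every hypertree exactly once. We recover this fact as the
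case $m=1$ of Theorem~\ref{theorem_chains}.

\section{A pairwise rule for triangulating the hypertree polytope}
\label{section_rule}

In a spanning tree $\sigma$ of $G$, the \emph{parent link} of a node
$z \neq r$ is the first link on the path from $z$ to $r$. Its other end is the
\emph{parent} of $z$. Let $a_\sigma \in \{0,1\}^{L}$ be the indicator vector of
the parent links of the \emph{vertices} $v \in V - \{r\}$. The parent links of
the hyperedges are not recorded.

\begin{definition}
For clockwise trees $\tau$ and $\sigma$ write $\tau \pre \sigma$ if the support
of $a_\sigma$ is contained in $\tau$. The two trees are \emph{compatible} if
$\tau \pre \sigma$ or $\sigma \pre \tau$.
\end{definition}

Note that $\tau \pre \tau$ always holds. We can now state our main result.

\begin{theorem}
\label{theorem_main}
Let $G$ be a connected plane bipartite graph. The sets
$\{f_{\tau_1}, \ldots, f_{\tau_k}\}$, where $\tau_1, \ldots, \tau_k$ are
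pairwise compatible clockwise trees, are the faces of a regular unimodular flag
triangulation of $P_G$. Over any field, the toric ideal of $P_G$ has a
quadratic Gr\"obner basis whose leading terms are the products
$y_{f_\tau} y_{f_\sigma}$ over the incompatible pairs $\{\tau,\sigma\}$.
\end{theorem}

The proof occupies Sections~\ref{section_tools} through~\ref{section_order}.
For ordinary graphs the rule takes the following form.

\begin{corollary}
\label{corollary_graphs}
Let $H$ be a connected plane graph and let $r$ be a vertex on its unbounded
face. For spanning trees $T$ and $T'$ of $H$ write $T \pre T'$ if every edge
$e \in T' - T$, directed toward $r$ in $T'$, runs counterclockwise around the
unique cycle in $T \cup \{e\}$. Then the sets of pairwise comparable spanning
trees form a regular unimodular flag triangulation of the spanning tree
polytope of $H$. Furthermore, the toric ideal of the cycle matroid of every
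planar graph has a quadratic Gr\"obner basis.
\end{corollary}

\begin{proof}
Loops lie in no spanning tree, so we may delete them. Let $G$ be the
subdivision of $H$. For each spanning tree $T$ of $H$ there is exactly one
clockwise tree $\tau$ of $G$ whose hypertree is the indicator vector of $T$.
Indeed, let $e \notin T$ have the ends $u$ and $v$, named so that $u \to v$
runs counterclockwise around the cycle in $T \cup \{e\}$. Then $\tau$ must omit
the link $ve$ and contain the link $ue$.

Let $\tau'$ correspond to $T'$. The support of $a_{\tau'}$ consists of the
links $ue$ such that $e \in T'$ leaves $u$ when it is directed toward $r$. Such
a link lies in $\tau$ exactly when $e \in T$, or when $e$ so directed runs
counterclockwise around its cycle. Hence $\tau \pre \tau'$ is equivalent to
$T \pre T'$, and Theorem~\ref{theorem_main} applies. For the last statement,
note that every planar graph has the same cycle matroid as some connected
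planar graph.
\end{proof}

\begin{remark}
{\em
Draw $K_4$ with the outer vertices $r,u,v$ in counterclockwise order and the
vertex $w$ inside. Then
$$
\{ru,uv,vw\} \pre \{ru,rv,rw\} \pre \{uw,rv,rw\} .
$$
The first and the last tree are not comparable, so the relation is not
transitive. These two trees partition the edge set. The Gr\"obner basis
replaces them by the pair $\{ru,uw,vw\} \pre \{uv,rv,rw\}$.
}
\end{remark}

\section{Tools: flows and potentials}
\label{section_tools}

\begin{definition}
A \emph{flow of level $m$} is a nonnegative vector $\alpha \in \R^{L}$ such
that $\sum_{e} \alpha(ve)$ equals $m$ for each vertex $v \neq r$ and equals $0$
for $v = r$. Its \emph{load} is the vector $x \in \R^{E}$ given by
$x(e) = \sum_{v} \alpha(ve)$.
\end{definition}

In a spanning tree $\sigma$, a hyperedge $e$ has one parent and
$\deg_\sigma(e)-1$ children. Hence $a_\sigma$ is a flow of level $1$ with load
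$f_\sigma$.

The \emph{potential} of a clockwise tree $\tau$ is the unique function $p_\tau$
on the nodes such that $p_\tau(r) = 0$ and $p_\tau(v) - p_\tau(e) = c(ve)$ for
all $ve \in \tau$. For a link $ve \notin \tau$, summing around the cycle
$C(\tau,ve)$ gives
$$
c(ve) - p_\tau(v) + p_\tau(e) = c \cdot \chi(C(\tau,ve)) > 0 .
$$
Thus every link $ve$ satisfies
\begin{equation}
\label{equation_potential}
p_\tau(v) - p_\tau(e) \leq c(ve),
\quad \text{with equality if and only if } ve \in \tau .
\end{equation}

The first lemma is complementary slackness for the transportation problem.

\begin{lemma}
\label{lemma_cost}
Let $\alpha$ and $\beta$ be flows with the same level and the same load, and
let $\alpha$ be supported in a clockwise tree $\tau$. Then
$c \cdot \beta \geq c \cdot \alpha$, with equality only if $\beta = \alpha$. In
particular, if $\beta$ is also supported in some clockwise tree, then
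$\beta = \alpha$.
\end{lemma}

\begin{proof}
The sum $\sum_{ve} (p_\tau(v) - p_\tau(e)) \, \beta(ve)$ depends only on the
level and the load of $\beta$. Evaluating it on $\alpha$ shows that it equals
$c \cdot \alpha$. By~\eqref{equation_potential} it is at most $c \cdot \beta$,
with equality only if $\beta$ is supported in $\tau$. In that case
$\beta - \alpha$ is supported in a tree and sums to zero at each node. Removing
one leaf at a time shows that it vanishes. The last statement follows by
exchanging the roles of $\alpha$ and $\beta$.
\end{proof}

Let $\|\tau\|$ denote the sum of $p_\tau(z)$ over all nodes $z$.

\begin{lemma}
\label{lemma_acyclic}
If $\tau \pre \sigma$ and $\tau \neq \sigma$, then $\|\tau\| > \|\sigma\|$.
\end{lemma}

\begin{proof}
Set $d = p_\tau - p_\sigma$, so that $d(r) = 0$. If a vertex $v$ has the parent
$e$ in $\sigma$, then $ve$ lies in both trees, and so $d(v) = d(e)$. If a
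hyperedge $e$ has the parent $u$ in $\sigma$, then
$$
p_\tau(u) - p_\tau(e) \leq c(ue) = p_\sigma(u) - p_\sigma(e) ,
$$
and so $d(e) \geq d(u)$. Thus $d$ weakly increases as we move away from $r$ in
$\sigma$, and it is nonnegative. It is not identically zero, since
by~\eqref{equation_potential} a clockwise tree is determined by its potential.
\end{proof}

\begin{definition}
A \emph{chain} of length $m$ is a sequence $(\tau_1, \ldots, \tau_m)$ of
clockwise trees, not necessarily distinct, such that $\tau_i \pre \tau_j$ for
all $i < j$. Its \emph{sum} is $f_{\tau_1} + \cdots + f_{\tau_m}$, and its
\emph{flow} is $a_{\tau_1} + \cdots + a_{\tau_m}$.
\end{definition}

By Lemma~\ref{lemma_acyclic}, a multiset of clockwise trees can be arranged
into a chain if and only if its members are pairwise compatible: list them by
decreasing value of $\|\cdot\|$. The flow of a chain has level $m$, its load is
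the sum of the chain, and it is supported in the single tree $\tau_1$. This
last observation is what turns a condition on pairs into a global one.

\begin{proposition}
\label{proposition_unique}
Two chains with the same length and the same sum are equal.
\end{proposition}

\begin{proof}
Let the chains be $(\tau_1, \ldots, \tau_m)$ and
$(\sigma_1, \ldots, \sigma_m)$ with $m \geq 1$. By Lemma~\ref{lemma_cost} they
have the same flow. Its support contains the supports of $a_{\tau_1}$ and
$a_{\sigma_1}$, and it is contained in both $\tau_1$ and $\sigma_1$. Hence
$\tau_1 \pre \sigma_1 \pre \tau_1$, and Lemma~\ref{lemma_acyclic} gives
$\tau_1 = \sigma_1$. Now remove this tree and use induction on $m$.
\end{proof}

\section{Verifying that every lattice point is the sum of a chain}
\label{section_existence}

The goal of this section is the following decomposition theorem.

\begin{theorem}
\label{theorem_chains}
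Every vector in $X_m$ is the sum of exactly one chain of length $m$.
\end{theorem}

We find the first tree of the chain in Proposition~\ref{proposition_first}, and
we show in Proposition~\ref{proposition_remainder} that it may be subtracted.

\subsection{Finding the first tree}

We use the perturbation that underlies the strongly feasible bases of the
network simplex method; see~\cite{Cunningham} and~\cite[Chapter~11]{AMO}.

\begin{proposition}
\label{proposition_first}
Let $m \geq 1$ and $x \in X_m$. Then there are a clockwise tree $\tau$ and a
flow $\alpha$ of level $m$ and load $x$ such that $\alpha$ is supported in
$\tau$ and $\alpha \geq a_\tau$.
\end{proposition}

\begin{proof}
Set $n = |V| + |E|$ and $\epsilon = 1/n$. Consider the transportation problem
on $G$ with cost vector $c$ in which each vertex $v \neq r$ has supply
$m - \epsilon$, the root has supply $(n-1)\epsilon$, and each hyperedge $e$ has
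demand $x(e) + \epsilon$. The total supply and the total demand both equal
$m(|V|-1) + |E|\epsilon$.

Let $A \subseteq E$ be nonempty and set $k = |N(A)|$. By~\eqref{equation_X} the
demand of $A$ is at most $m(k-1) + |E|\epsilon$. The supply of $N(A)$ is
$$
\begin{cases}
m(k-1) + (n-k)\epsilon & \text{if } r \in N(A), \\
m(k-1) + m - k\epsilon & \text{if } r \notin N(A).
\end{cases}
$$
Since $m \geq n\epsilon$ and $n - k \geq |E|$, in both cases the supply covers
the demand. By the supply--demand form of Hall's theorem the problem is
feasible. Its feasible region is bounded, so it has an optimal basis. As $G$ is
connected, this is a spanning tree $\tau$ which supports a nonnegative solution
$\alpha'$ and whose reduced costs $c \cdot \chi(C(\tau,\ell))$, for
$\ell \notin \tau$, are all nonnegative. By the choice of $c$, the tree $\tau$
is a clockwise tree.

Let $\alpha$ be the unique real vector supported in $\tau$ which meets the
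supplies and demands obtained by replacing $\epsilon$ with $0$. Take a node
$z \neq r$ with parent link $\ell$, and let $D$ consist of $z$ and its
descendants. Since $\ell$ is the only link of $\tau$ with exactly one end in
$D$, we have
\begin{align*}
\alpha(\ell) &= m|D \cap V| - x(D \cap E), &
\alpha'(\ell) &= \alpha(\ell) - |D|\epsilon & &\text{if } z \in V, \\
\alpha(\ell) &= x(D \cap E) - m|D \cap V|, &
\alpha'(\ell) &= \alpha(\ell) + |D|\epsilon & &\text{if } z \in E.
\end{align*}
Here $\alpha(\ell)$ is an integer, $\alpha'(\ell) \geq 0$ and
$0 < |D|\epsilon < 1$. Therefore $\alpha(\ell) \geq 1$ in the first case and
$\alpha(\ell) \geq 0$ in the second, that is, $\alpha \geq a_\tau$.
\end{proof}

\subsection{Closed sets of nodes}

We now come to the step which depends on planarity.

\begin{lemma}
\label{lemma_disc}
Let $\tau$ be a clockwise tree. Let $C$ be a cycle of $G$ which can be
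traversed so that all of its links $\ell_1, \ldots, \ell_t$ outside $\tau$ are
traversed forward. Then each cycle $C(\tau,\ell_i)$ lies in the closed disc
bounded by $C$.
\end{lemma}

\begin{proof}
We have $\chi(C) = \sum_{i=1}^{t} \chi(C(\tau,\ell_i))$, because the difference
of the two sides is a circulation supported in a tree. Expand both sides in the
linearly independent vectors $\partial F$ using~\eqref{equation_faces}. All
cycles on the right-hand side run clockwise, so no cancellation occurs. Hence
every face inside $C(\tau,\ell_i)$ is also inside $C$. Each link of
$C(\tau,\ell_i)$ lies on the boundary of such a face, and the result follows.
\end{proof}

Call a set $S$ of nodes \emph{closed} if it is nonempty, does not contain $r$,
and contains all neighbors of each of its hyperedges. Call $S$ \emph{filled}
if, whenever it contains all nodes of a cycle, it also contains all nodes
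inside that cycle.

\begin{lemma}
\label{lemma_component}
Let $\tau$ be a clockwise tree and let $S$ be closed and filled. Then the
forest induced by $\tau$ on $S$ has a component whose node set is closed.
\end{lemma}

\begin{proof}
Suppose not. Then each component contains a hyperedge with a neighbor outside
this component. As $S$ is closed, the neighbor lies in another component, and
so the link joining the two is not in $\tau$. Following such links from one
component to the next, we obtain distinct components $K_1, \ldots, K_t$ with
$t \geq 2$, hyperedges $e_i \in K_i$ and vertices $v_i \in K_i$ such that each
$v_{i+1}e_i$ is a link outside $\tau$. Here the indices are taken modulo $t$.

Join $v_i$ to $e_i$ by the path in $K_i$. These paths and the $t$ links form a
cycle $C$ whose nodes lie in $S$. Traversing $C$ so that the index decreases,
we cross each link $v_{i+1}e_i$ forward. By Lemma~\ref{lemma_disc}, the path in
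$\tau$ from $e_1$ to $v_2$ lies in the closed disc bounded by $C$. Since $S$ is
filled, all nodes of this path lie in $S$. Hence $K_1 = K_2$, a contradiction.
\end{proof}

\subsection{Subtracting the first tree}

For a flow $\gamma$ and a closed set $S$ define the \emph{outflow}
$$
\out(\gamma,S) = \sum_{v \in S,\ e \notin S} \gamma(ve) .
$$
Every link ending at a hyperedge of $S$ begins in $S$, and $r \notin S$. Hence,
if $\gamma$ has level $k$ and load $x$, then
\begin{equation}
\label{equation_outflow}
\out(\gamma,S) = k|S \cap V| - x(S \cap E) .
\end{equation}

\begin{proposition}
\label{proposition_remainder}
Let $m$, $x$, $\tau$ and $\alpha$ be as in
Proposition~\ref{proposition_first}. Then $x - f_\tau \in X_{m-1}$.
\end{proposition}

\begin{proof}
The vector $\beta = \alpha - a_\tau$ is a flow of level $m-1$, supported in
$\tau$, with load $x' = x - f_\tau$. Thus $x'$ is a nonnegative integer vector
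and $x'(E) = (m-1)(|V|-1)$. Let $A \subseteq E$ be nonempty. If $r \in N(A)$,
then the vertices of $N(A)$ send a total of $(m-1)(|N(A)|-1)$, which gives the
required bound on $x'(A)$. Otherwise $A \cup N(A)$ is closed.
By~\eqref{equation_outflow} it therefore suffices to prove
\begin{equation}
\label{equation_goal}
\out(\beta,S) \geq m-1 \quad \text{for every closed set } S .
\end{equation}

We first reduce to the case when $S$ is filled. Suppose that $S$ contains all
nodes of a cycle $C$, and add to $S$ all nodes inside $C$. The root is not
added, since it lies on the unbounded face. All neighbors of an added node lie
on $C$ or inside $C$. Hence the enlarged set is again closed, and every link
leaving it also leaves $S$. So the outflow does not increase. After repeating
this step we may assume that $S$ is filled.

By Lemma~\ref{lemma_component}, the forest induced by $\tau$ on $S$ has a
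closed component $K$. Every link of $\tau$ leaving $K$ also leaves $S$, and
$\beta$ is supported in $\tau$. Therefore
$$
\out(\beta,S) \geq \out(\beta,K) = \out(\alpha,K) - \out(a_\tau,K) .
$$
As $K$ is a subtree of $\tau$, only one of its nodes has its parent outside
$K$. Thus $\out(a_\tau,K) \leq 1$. On the other hand,
$x(K \cap E) \leq m(|K \cap V| - 1)$. This follows from~\eqref{equation_X} when
$K$ contains a hyperedge, and it is trivial otherwise.
By~\eqref{equation_outflow} we obtain $\out(\alpha,K) \geq m$, which
proves~\eqref{equation_goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_chains}]
Uniqueness is Proposition~\ref{proposition_unique}. We prove existence by
induction on $m$. The set $X_0$ contains only the zero vector, which is the sum
of the empty chain. For $m \geq 1$ and $x \in X_m$, choose $\tau_1 = \tau$ and
$\alpha$ by Proposition~\ref{proposition_first}. By
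Proposition~\ref{proposition_remainder} and induction, $x - f_{\tau_1}$ is the
sum of a chain $(\tau_2, \ldots, \tau_m)$. If $m = 1$ we are done. Otherwise
the flows $a_{\tau_2} + \cdots + a_{\tau_m}$ and $\alpha - a_{\tau_1}$ have the
same level and load, and they are supported in the clockwise trees $\tau_2$ and
$\tau_1$, respectively. They are equal by Lemma~\ref{lemma_cost}. Hence each
$a_{\tau_j}$ is supported in $\tau_1$, and $(\tau_1, \ldots, \tau_m)$ is a
chain with sum $x$.
\end{proof}

\section{The term order}
\label{section_order}

By Theorem~\ref{theorem_chains} and~\eqref{equation_inclusion}, the map
$\tau \mapsto f_\tau$ is a bijection from the clockwise trees to the lattice
points of $P_G$, and $P_G$ has the integer decomposition property. We
abbreviate $y_{f_\tau}$ to $y_\tau$, and we give this variable the
\emph{weight} $c \cdot a_\tau$. Order the variables linearly so that
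$y_\tau < y_\sigma$ whenever $\|\tau\| > \|\sigma\|$. By
Lemma~\ref{lemma_acyclic}, the relation $\tau \pre \sigma$ implies
$y_\tau \leq y_\sigma$.

Compare two monomials first by degree and then by total weight. Break the
remaining ties reverse lexicographically: at the smallest variable where the
exponents differ, the monomial with the larger exponent is the smaller one.
This defines a term order $\prec$.

\begin{proposition}
\label{proposition_smallest}
If $(\tau_1, \ldots, \tau_m)$ is a chain, then $y_{\tau_1} \cdots y_{\tau_m}$
is the smallest monomial of its fiber with respect to $\prec$.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m = 0$ being trivial. Set
$M = y_{\tau_1} \cdots y_{\tau_m}$, and let
$M' = y_{\sigma_1} \cdots y_{\sigma_m}$ be a different monomial of the same
fiber. Let $\alpha$ be the flow of the chain and set
$\beta = a_{\sigma_1} + \cdots + a_{\sigma_m}$. These flows have the same level
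and load, and the weights of $M$ and $M'$ are $c \cdot \alpha$ and
$c \cdot \beta$. If $\beta \neq \alpha$, then Lemma~\ref{lemma_cost} gives
$M \prec M'$.

If $\beta = \alpha$, then the weights agree and each $a_{\sigma_i}$ is
supported in $\tau_1$. Hence $y_{\tau_1}$ is the smallest variable occurring in
either monomial. If it does not divide $M'$, then $M \prec M'$ by the
tie-breaking rule. Otherwise we cancel it from both monomials and apply the
induction hypothesis to the chain $(\tau_2, \ldots, \tau_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
By Theorem~\ref{theorem_chains} every fiber contains the monomial of a chain,
and by Proposition~\ref{proposition_smallest} this monomial is the smallest one
of the fiber. Thus the monomials outside the initial ideal of $I_{P_G}$ are
exactly the monomials of chains. These are the monomials whose variables are
indexed by pairwise compatible trees. Hence the initial ideal is generated by
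the products $y_\tau y_\sigma$ over the incompatible pairs. Such a product is
squarefree, since each tree is compatible with itself. Subtracting from each of
these products the smallest monomial of its fiber yields a quadratic Gr\"obner
basis. The statement about the triangulation now follows from
Theorem~\ref{theorem_Sturmfels}.
\end{proof}

We record two consequences.

\begin{corollary}
Let $P$ be the spanning tree polytope of a connected planar graph or, more
generally, the hypertree polytope of a connected plane bipartite graph. Then
the toric ring of $P$ is Koszul over every field. Furthermore, there is a
simplicial complex which has exactly $h^{*}_i(P)$ faces of cardinality $i$ for
all $i$.
\end{corollary}

\begin{proof}
An algebra defined by a quadratic Gr\"obner basis is Koszul. The
$h^{*}$-vector of $P$ is the $h$-vector of any unimodular triangulation of $P$,
and so it is the $h$-vector of a flag Cohen--Macaulay complex. By a theorem of
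Caviglia, Constantinescu and Varbaro~\cite{CCV}, every such vector is the
$h$-vector of a balanced Cohen--Macaulay complex. Stanley~\cite{Stanley} proved
that the $h$-vector of such a complex is the $f$-vector of a simplicial
complex.
\end{proof}

\section{Concluding Remarks}

Our method does not reach all graphs. For an arbitrary connected bipartite
graph one may choose a generic cost vector $c$, and replace the clockwise trees
by the trees all of whose cycles $C(\tau,\ell)$ have positive cost.
Section~\ref{section_tools} and Proposition~\ref{proposition_first} remain
valid, so a lattice point is still the sum of at most one chain. However, for
the spanning tree polytope of $K_{3,3}$ existence fails for every such $c$.

To see this, let the color classes of $K_{3,3}$ be $\{r,u,v\}$ and $\{1,2,3\}$.
Number the second class so that the signed costs of the three subdivided paths
$u \to i \to v$ increase with $i$. Let $T = \{r2,u2,v2,u1,v3\}$ and let $\tau$
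be the corresponding tree of the subdivision. The arrows $2 \to r$ and
$u \to 1 \to v \to 3 \to u$ define a flow $\beta$ of level $1$ supported in
$\tau$. The load $x$ of $a_\tau + \beta$ is the sum of the indicator vectors of
the spanning trees $\{r2,u2,u1,v1,v3\}$ and $\{r2,v2,v3,u3,u1\}$. As in the
proof of Proposition~\ref{proposition_unique}, a chain with sum $x$ would have
to begin with $\tau$. But the load of $\beta$ contains a cycle, so no such chain
exists. This excludes only our rule, and not the existence of some other
quadratic triangulation. Does the spanning tree polytope of $K_{3,n}$ have one
for every $n$?

By Corollary~\ref{corollary_graphs}, the normalized volume of the spanning tree
polytope of a plane graph is the number of maximal sets of pairwise comparable
spanning trees. In particular, this number depends neither on the embedding nor
on the root. It would be interesting to prove this bijectively, and to find a
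statistic on the maximal chains whose distribution is the $h^{*}$-vector.

\end{document}
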